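# Strongly Convergent Matrix Models for the Compact Quantum Groups $A_u(Q)$ and $B_u(Q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the reduced and the universal $C^*$-algebras of $A_u(Q)$ and $B_u(Q)$ can be approximated by matrices, simultaneously in norm and in trace, exactly when the Haar state is a trace. In that case both algebras are MF. This extends the Haagerup–Thorbjørnsen theorem on matrix approximation from free groups to the universal quantum groups. The proof alters finite dimensional representations in small rank, along a homotopy from the counit to a tempered representation.

## Introduction

For $Q\in GL(n,\mathbb C)$, the compact quantum groups $A_u(Q)$ and $B_u(Q)$ of Van Daele and Wang [VW] are generated by the entries of a unitary matrix $u=(u_{ij})$, subject to

$$A_u(Q):\quad u^tQ\bar uQ^{-1}=I_n=Q\bar uQ^{-1}u^t,$$
$$B_u(Q):\quad u^tQuQ^{-1}=I_n=QuQ^{-1}u^t.$$

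Wang [W2] classified those with irreducible $u$ and decomposed the others into free products. Their operator algebras have since been studied by comparison with those of free groups (see [B2], [VV], [BV]). A central theorem on free groups, due to Haagerup and Thorbjørnsen [HT], says that the generators of $C_r^*(\mathbb F_n)$ are strong limits of matrices. It has been extended to other groups, notably the right-angled Artin groups [MT]. Does it hold for the universal quantum groups?

To state the question precisely, let $\mathcal A$ be the Hopf $*$-algebra of a compact matrix quantum group, $h$ its Haar state, and $\|\cdot\|_\mu$ a $C^*$-norm on $\mathcal A$. A *strong matrix model* for $\mu$ is a sequence of families $U^{(k)}=(U^{(k)}_{ij})$ in $M_{N_k}(\mathbb C)$ such that, for every noncommutative $*$-polynomial $F$,

$$\|F(U^{(k)})\|\to\|F(u)\|_\mu,\qquad \operatorname{tr}F(U^{(k)})\to h(F(u)).$$

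Here $\operatorname{tr}$ is the normalized trace. Such a model makes the completion of $\mathcal A$ an MF algebra in the sense of [BK].

For $Q=I_n$, convergence of the traces alone was obtained by Brannan, Collins and Vergnioux [BCV] and by Chirvasitu [C1], [C2]. Brannan [Br2] proved strong convergence in a different limit, where $n\to\infty$. To our knowledge, for fixed $n\ge3$ neither the reduced nor the universal algebra was known to be MF.

We answer the question for every $Q$ and for both norms: **a strong matrix model exists if and only if $h$ is a trace** (Theorem 3). Section 1 gives a general way to turn convergence of traces into strong convergence. Section 2 verifies its hypothesis for $B_u(I_n)$. Section 3 reaches arbitrary $Q$ through Wang's decompositions.

Several ideas are borrowed. Spreading a homotopy along a quasicentral approximate unit goes back to Voiculescu [V1]; see also Manuilov–Thomsen [MaT] and Shulman [Sh]. Absorption in the trace-kernel ideal is modelled on Schafhauser [S1], [S2]. Our homotopy condition strengthens Cuntz's $K$-amenability [Cu], which Voigt [Vo] proved for $B_u(Q)$ with irreducible $u$. The states in Section 2 are the central states of [Br1] and [DFY]. The tempered representation at the endpoint of our path is closely related to the cocycle of Fima and Vergnioux [FV].

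Throughout, $A$ and $A_r$ are the universal and reduced completions of $\mathcal A$. We write $\Delta(a)=\sum a_{(1)}\otimes a_{(2)}$ for the coproduct, $\varepsilon$ for the counit, and $\lambda$ for the GNS representation of $h$ on $L^2$, with cyclic vector $\hat1$. Representations are unital, and Hilbert spaces are separable.

## 1. Correction of matrix models

Call a representation of $A$ *tempered* if it factors through $A_r$, and put $\sigma\times\pi=(\sigma\otimes\pi)\Delta$. The map

$$x\otimes\lambda(a)\hat1\longmapsto\sum\sigma(a_{(1)})x\otimes\lambda(a_{(2)})\hat1 \tag{1.1}$$

is a unitary equivalence from $1\otimes\lambda$ to $\sigma\times\lambda$. It is isometric by invariance of $h$ and onto by bijectivity of the antipode. This remains true when $\sigma$ acts on a Hilbert $C^*$-module, and there is a similar equivalence for $\lambda\times\sigma$. Hence $\sigma\times\pi$ is tempered as soon as one of $\sigma,\pi$ is.

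We call a $C^*$-norm $\mu$ *ideal* if $\sigma\times\pi$ is $\mu$-continuous whenever $\sigma$ is. The reduced and universal norms are ideal. By (1.1), every ideal norm dominates the reduced one.

Consider the following two conditions on a compact matrix quantum group.

**(M)** There are representations $\rho_k:A\to M_{N_k}(\mathbb C)$, with $N_k\to\infty$, such that $\operatorname{tr}\circ\rho_k\to h$ pointwise.

**(H)** There are representations $\pi_s$, $0\le s\le1$, on one Hilbert space $V$ such that:

- for each $a$, the map $s\mapsto\pi_s(a)$ is norm continuous and $\pi_s(a)-\pi_0(a)$ is compact;
- $\pi_0$ is tempered;
- $\pi_1=\varepsilon\oplus\beta$ with $\beta$ tempered (possibly zero).

It suffices to check continuity and compactness on generators. If $A=A_r$, then (H) holds with $\pi_s=\varepsilon$.

**THEOREM 1.** *Assume (H), and let $(\rho_k)$ be any sequence as in (M). Then every ideal norm has a strong matrix model $U^{(k)}$ with*

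$$\operatorname{rank}\big(U^{(k)}_{ij}-\rho_k(u_{ij})\big)=o(N_k).$$

Fix a free ultrafilter $\omega$. Let $B=\prod_\omega M_{N_k}(\mathbb C)$ be the norm ultraproduct, $\tau$ its limit trace, and

$$\mathcal J=\{x\in B:\tau(x^*x)=0\}.$$

Discarding small singular values shows that each $x\in\mathcal J$ satisfies $x=xp$ for some projection $p\in\mathcal J$. We also use the usual diagonal argument: countably many norm and trace conditions on bounded unknowns in $B$ can be met exactly, provided each finite set of them can be met approximately.

An *isometry* of Hilbert $B$-modules will mean a $B$-linear map preserving inner products. It need not have an adjoint.

**LEMMA 1.** *Let $\rho:A\to B$ be a unital homomorphism with $\tau\rho=h$. Let $0\le e\in\mathcal J$ and $E=\overline{eB}$. Let $\sigma:A\to\mathcal L(E)$ be a unital homomorphism, and let $\beta$ be a tempered representation on $K$. Then there is an isometry $W:E\otimes K\to B$ such that*

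$$W\,(\sigma\times\beta)(a)=\rho(a)W\quad(a\in A),\qquad eW=0 .$$

*Proof.* Choose a projection $p\in\mathcal J$ with $pe=e$. We first find $z_1,z_2,\dots\in B$ with

$$z_i^*\rho(a)z_j=\delta_{ij}h(a)p,\qquad p\rho(a)z_j=0\qquad(a\in A). \tag{1.2}$$

It is enough to do this approximately, for $i,j\le m$ and for $a$ in a finite set $S\ni1$ of self-adjoint elements. Lift $\rho(a)$ to bounded self-adjoint matrices $x_k^a$, with $x_k^1=1$. Lift $p$ to projections $p_k$ of rank $r_k$, so that $r_k/N_k\to0$ along $\omega$.

We choose $mr_k$ unit vectors in succession. At each step let $L$ be the orthogonal complement of the spaces $x_k^a\operatorname{ran}p_k$ and of the vectors $x_k^a\xi$, where $a\in S$ and $\xi$ was chosen earlier. Its codimension is at most $|S|(m+1)r_k=o(N_k)$.

For a uniformly random unit vector $\xi\in L$, the number $\langle\xi,x_k^a\xi\rangle$ has mean $h(a)+o(1)$ and variance at most $\|x_k^a\|^2/\dim L$. These bounds are uniform over the steps. So the next vector can be chosen with $\langle\xi,x_k^a\xi\rangle$ close to $h(a)$ for all $a\in S$.

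The compression of $x_k^a$ to the span of the chosen vectors is then diagonal, and close in norm to $h(a)$. Dividing the vectors into $m$ groups of size $r_k$ gives the required partial isometries. This proves (1.2).

By (1.2), sending $x\otimes\lambda(a)\hat1$ in the $j$-th copy of $E\otimes L^2$ to $\rho(a)z_jx$ defines an isometry intertwining $1\otimes\lambda^{\oplus\infty}$ with $\rho$. Its range is killed by $e$. Composing with the inverse of (1.1) proves the lemma for $\beta=\lambda^{\oplus\infty}$. Call the resulting isometry $W_0$.

For general $\beta$, fix an orthonormal basis $(v_i)$ of $K$. We seek $w_i\in B$ with $ew_i=0$ and

$$w_i^*\rho(a)w_j=\sum\langle e,\sigma(a_{(1)})e\rangle\,\langle v_i,\beta(a_{(2)})v_j\rangle\qquad(a\in\mathcal A). \tag{1.3}$$

Since $\beta$ is tempered, any finitely many of the numbers $\langle v_i,\beta(a)v_j\rangle$ can be approximated by $\langle\eta_i,\lambda^{\oplus\infty}(a)\eta_j\rangle$, with $\|\eta_i\|\le2$. The elements $W_0(e\otimes\eta_i)$ then solve any given finite part of (1.3) approximately. Hence there is an exact solution.

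Set $W(eb\otimes v_i)=w_ib$. By (1.3), this extends to an isometry with

$$(Wx)^*\rho(a)Wy=\langle x,(\sigma\times\beta)(a)y\rangle .$$

Expanding $z^*z$ for $z=\rho(a)Wy-W(\sigma\times\beta)(a)y$ now gives $z=0$. Q.E.D.

**LEMMA 2.** *Let $\rho:A\to B$ be a unital homomorphism and $W:X\to B$ an isometry of Hilbert $B$-modules. Let $\kappa,\kappa':A\to\mathcal L(X)$ be unital homomorphisms such that $W\kappa(a)=\rho(a)W$ and $\kappa'(a)-\kappa(a)\in\mathcal K(X)$. Let $\Psi:\mathcal K(X)\to B$ be the embedding $\theta_{x,y}\mapsto Wx(Wy)^*$, and let $D$ be its image. Then*

$$\rho'(a)=\rho(a)+\Psi\big(\kappa'(a)-\kappa(a)\big)$$

*is a unital homomorphism, and*

$$\|\rho'(a)\|=\max\big\{\|\kappa'(a)\|,\ \operatorname{dist}(\rho(a),D)\big\}.$$

*Proof.* We have $\rho(a)\Psi(T)=\Psi(\kappa(a)T)$ for $T\in\mathcal K(X)$. Put $T_a=\kappa'(a)-\kappa(a)$. The identity

$$T_{ab}=\kappa(a)T_b+T_a\kappa(b)+T_aT_b$$

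shows that $\rho'$ is multiplicative.

Moreover, $D$ is an ideal of the $C^*$-algebra $C=\rho(A)+D$, and $\rho'(a)\Psi(T)=\Psi(\kappa'(a)T)$. The norm formula follows because $C\to M(D)\oplus C/D$ is injective. Q.E.D.

*Proof of Theorem 1.* Let $\rho=(\rho_k):A\to B$. We treat the reduced norm first.

Let $I=\ker\lambda$. Since $\tau\rho=h$, we have $\rho(I)\subset\mathcal J$. Apply the diagonal argument to an approximate unit of $I$ that is quasicentral in $A$. This gives $e\in\mathcal J$ with

$$0\le e\le1,\qquad [e,\rho(A)]=0,\qquad e\rho(x)=\rho(x)\quad(x\in I).$$

Let $E=\overline{eB}$, and let $\sigma$ be the action of $A$ on $E$ by left multiplication through $\rho$. Put $X=E\otimes V$ and

$$\kappa=\sigma\times\pi_1=\sigma\oplus(\sigma\times\beta).$$

Use the inclusion $E\subset B$ on the first summand and Lemma 1 on the second. The two ranges are orthogonal, so we obtain an isometry $W:X\to B$ intertwining $\kappa$ with $\rho$.

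Functional calculus turns the function $t\mapsto\pi_{1-t}(a)$ into an element $\pi_{1-e}(a)$ of $C^*(1,e)\otimes B(V)$. These elements commute with $\rho(A)\otimes1$. Hence

$$\tilde\kappa(a)=\sum\big(\rho(a_{(1)})\otimes1\big)\,\pi_{1-e}(a_{(2)})$$

defines a homomorphism from $A$ to $C^*(\rho(A),e)\otimes_{\min}B(V)$. Let $\kappa'$ be its action on $X$. The function $t\mapsto\pi_{1-t}(a)-\pi_1(a)$ lies in $C_0((0,1],\mathcal K(V))$, so $\kappa'(a)-\kappa(a)\in\mathcal K(X)$.

We claim that $\tilde\kappa$ is tempered. Fix $a\in\mathcal A$ and represent $C^*(\rho(A),e)$ faithfully on a Hilbert space. Decompose this space using the spectral projections of $e$ for the point $1$ and for short intervals partitioning $[0,1)$. All the pieces are invariant under $\rho(A)$.

On the piece where $e=1$, the homomorphism $\tilde\kappa$ is a product with $\pi_0$, so it is tempered. On a piece corresponding to $[t,t')$, the ideal $\rho(I)$ acts as zero, because $(1-e)\rho(I)=0$. There $\tilde\kappa(a)$ is close to the value at $a$ of the product of a tempered representation with $\pi_{1-t}$. Refining the partition gives $\|\tilde\kappa(a)\|\le\|\lambda(a)\|$, as claimed.

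Now apply Lemma 2. Its algebra $D$ lies in $\mathcal J$ and contains $\overline{eBe}$, hence contains $\rho(I)$. Therefore $\rho'$ kills $I$ and agrees with $\rho$ modulo $\mathcal J$. Since $\tau\rho'=h$ is faithful on $A_r$, we get $\|\rho'(a)\|=\|\lambda(a)\|$.

Next let $\mu$ be any ideal norm, with completion $A_\mu$. The cone $C=C_0((0,1],A_\mu)$ is quasidiagonal [V1]. Place its matrix approximations in corners of $M_{N_k}(\mathbb C)$ of size $o(N_k)$. This gives an embedding $\theta:C\to\mathcal J$.

Now take $e=\theta(t\cdot1)$, so that $E=\overline{eB}=\overline{\theta(C)B}$. With $X=E\otimes V$, the map $\theta$ induces embeddings

$$M(C)\subset\mathcal L(E),\qquad M(C\otimes\mathcal K(V))\subset\mathcal L(X).$$

Let $\kappa(a)$ and $\kappa'(a)$ be the multipliers

$$t\mapsto(\mathrm{id}_{A_\mu}\times\pi_0)(a),\qquad t\mapsto(\mathrm{id}_{A_\mu}\times\pi_t)(a).$$

Their difference lies in $C\otimes\mathcal K(V)\subset\mathcal K(X)$. Since $\mu$ is ideal and $\pi_1$ contains $\varepsilon$, we have $\|\kappa'(a)\|=\|a\|_\mu$.

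As $\pi_0$ is tempered, Lemma 1 gives an isometry intertwining $\kappa$ with $\rho'$. Lemma 2 then gives a homomorphism $\rho''$ that agrees with $\rho$ modulo $\mathcal J$. It satisfies $\|\rho''(a)\|=\|a\|_\mu$, since $\|\rho'(a)\|\le\|a\|_\mu$.

Finally, fix $\eta>0$ and finitely many polynomials $F$. Consider the set of $k$ for which there are matrices $U_{ij}$ of norm at most $2$ with

$$\operatorname{rank}(U_{ij}-\rho_k(u_{ij}))\le\eta N_k,\qquad \big|\,\|F(U)\|-\|F(u)\|_\mu\big|<\eta .$$

Lifting $\rho''(u_{ij})$ shows that this set belongs to $\omega$. Since $\omega$ was arbitrary, the set is cofinite. A diagonal choice gives the sequence $U^{(k)}$. Its traces converge because of the rank bound. Q.E.D.

## 2. The quantum groups $B_u(I_n)$

The algebra $B_u(I_n)$ is generated by self-adjoint elements $u_{ij}$ forming a unitary matrix. For $n\le2$ its universal and reduced norms coincide [B2], so (H) holds. We assume $n\ge3$ in the following construction.

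By [B1], the intertwiners between tensor powers of $u$ are the Temperley–Lieb maps generated by $\sum_ie_i\otimes e_i$. The irreducible representations $v^m$ act on $H_m=P_m(\mathbb C^n)^{\otimes m}$, where $P_m$ is the Jones–Wenzl projection.

Define polynomials by $f_0=1$, $f_1=x$ and $f_{m+1}=xf_m-f_{m-1}$. Then $d_m=\dim H_m=f_m(n)$, and the character of $v^m$ is $f_m(\chi)$, where $\chi=\sum_iu_{ii}$. Put $\gamma_m=(d_{m-1}/d_m)^{1/2}$ and $\gamma_0=0$. Let $\Omega$ be the unit vector of $H_0=\mathbb C$.

For $\xi\in H_m$, set

$$L_i\xi=P_{m+1}(e_i\otimes\xi),\qquad R_j\xi=P_{m+1}(\xi\otimes e_j).$$

Then $L_iR_j=R_jL_i$ and $\sum_jR_jR_j=0$. Also $\sum_iL_iL_i^*=\sum_jR_jR_j^*=1$ on $H_m$ for $m\ge1$. Wenzl's recursion for $P_{m+1}$ says that

$$\xi\otimes e_j\mapsto(R_j\xi,\ \gamma_mR_j^*\xi),\qquad e_i\otimes\xi\mapsto(L_i\xi,\ \gamma_mL_i^*\xi) \tag{2.1}$$

are unitary intertwiners from $H_m\otimes H_1$ and $H_1\otimes H_m$ onto $H_{m+1}\oplus H_{m-1}$.

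**LEMMA 3.** *On $H_m$ we have*

$$L_i^*R_j=R_jL_i^*+(-1)^md_m^{-1}L_iR_j^*\qquad(m\ge1), \tag{2.2}$$

$$\sum_kR_kL_i^*R_k=(-1)^md_m^{-1}L_i\qquad(m\ge0). \tag{2.3}$$

*Proof.* Identity (2.3) is clear for $m=0$. For $m\ge1$, (2.1) gives

$$\xi\otimes e_j=R_j\xi+\gamma_m^2\sum_kR_kR_j^*\xi\otimes e_k .$$

Contract the first tensor factor with $e_i$ and apply $P_m$. This gives

$$R_jL_i^*=L_i^*R_j+\gamma_m^2\sum_kR_kL_i^*R_kR_j^*.$$

So (2.3) on $H_{m-1}$ implies (2.2) on $H_m$. Multiplying (2.2) on the left by $R_j$ and summing over $j$ gives (2.3) on $H_m$. Q.E.D.

The next lemma is a version of the argument of Cowling, Haagerup and Howe [CHH].

**LEMMA 4.** *Let $\pi$ be a representation of $A$, and let $\varphi=\langle\xi,\pi(\cdot)\xi\rangle$. Suppose that the matrices $\varphi(v^m)$ have operator norm at most $c/d_m$. Then the cyclic representation generated by $\xi$ is tempered.*

*Proof.* Let $a$ be a linear combination of coefficients of $v^0,\dots,v^r$. The orthogonality relations and the Cauchy–Schwarz inequality give

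$$|\varphi(a)|\le c\sqrt{r+1}\;h(a^*a)^{1/2}.$$

Hence, for fixed $a,x\in\mathcal A$,

$$\varphi(x^*(a^*a)^kx)\le c'\sqrt k\,\|\lambda(a)\|^{2k},$$

with $c'$ independent of $k$. By Hölder's inequality,

$$\varphi(x^*a^*ax)\le\varphi(x^*(a^*a)^kx)^{1/k}\,\varphi(x^*x)^{1-1/k}.$$

Letting $k\to\infty$ gives $\|\pi(a)\pi(x)\xi\|\le\|\lambda(a)\|\,\|\pi(x)\xi\|$. Q.E.D.

**THEOREM 2.** *For every $n$, the quantum group $B_u(I_n)$ satisfies (M) and (H).*

*Proof.* By Chirvasitu's theorem [C1], [C2], the finite dimensional $*$-representations separate the points of $\mathcal A$. The set of pointwise limits of their normalized traces is closed, convex and stable under convolution. It therefore contains a state $\varphi$ that is faithful on $\mathcal A$.

If $\varphi(v^m)\xi=\xi$, then $y_i=\sum_jv^m_{ij}\xi_j-\xi_i$ satisfies $\varphi(\sum_iy_i^*y_i)=0$. So $\xi$ is invariant under $v^m$, and $\xi=0$ unless $m=0$. Thus the Cesàro means of the convolution powers of $\varphi$ converge to $h$. This proves (M).

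We prove (H) for $n\ge3$. Let $V=\bigoplus_{m\text{ even}}H_m$. For $s\in[0,1]$ and $m$ even, define

$$b_0=s,\qquad b_m=-\frac{d_{m-1}}{d_m-1}\,b_{m-2},\qquad c_m=\sqrt{1-b_m^2}.$$

Since $d_m-1\ge2d_{m-1}$ for $m\ge2$, we have $|b_m|\le2^{-m/2}$.

By (2.1), both $V\otimes H_1$ and $H_1\otimes V$ are identified with $\bigoplus_{m\text{ even}}(H_{m+1}\oplus H_{m+1})$. The first copy of $H_{m+1}$ comes from $H_m$, and the second from $H_{m+2}$. Let $\Sigma_s:V\otimes H_1\to H_1\otimes V$ be the unitary intertwiner whose $m$-th block is

$$\begin{pmatrix}b_m&c_m\\c_m&-b_m\end{pmatrix}.$$

Write $\Sigma_s(\xi\otimes e_j)=\sum_ie_i\otimes\pi_s(u_{ij})\xi$. On $H_m$ this reads

$$\pi_s(u_{ij})=c_m\gamma_{m+2}L_iR_j+\big(b_mL_i^*R_j-b_{m-2}\gamma_m^2L_iR_j^*\big)+c_{m-2}\gamma_mL_i^*R_j^*, \tag{2.4}$$

where the terms with index $m-2$ are absent for $m=0$.

The first term on $H_m$ is adjoint to the last term on $H_{m+2}$. For $m\ge2$, the recursion for $b_m$ and (2.2) turn the middle term into

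$$b_m\big(L_i^*R_j+(1-d_m^{-1})L_iR_j^*\big)=b_m\big(R_jL_i^*+L_iR_j^*\big),$$

which is self-adjoint. For $m=0$ the middle term is $s\delta_{ij}$. So the operators $\pi_s(u_{ij})$ are self-adjoint, and $\pi_s$ is a representation of $A$.

The blocks of $\Sigma_s$ are finite dimensional and continuous in $s$, and $b_m\to0$ uniformly in $s$. This gives the continuity and compactness required in (H).

At $s=1$ we have $c_0=0$. Hence $\pi_1=\varepsilon\oplus\beta$, with $\beta$ acting on $V\ominus H_0$. The spaces $L_iR_jH_m$ span $H_{m+2}$. By (2.4), $\Omega$ is therefore cyclic for $\pi_0$, and the subspace $H_2$ is cyclic for $\beta$. It remains to show that $\pi_0$ and $\beta$ are tempered.

Let $\varphi_s=\langle\Omega,\pi_s(\cdot)\Omega\rangle$. Up to reversal of the tensor factors, $\varphi_s(u^{\otimes m})$ is the compression to $H_0$ of a composite of $m$ copies of $\Sigma_s$. It is thus a Temperley–Lieb map, so $\varphi_s(v^m)$ is a scalar. Also $\pi_s(\chi)\Omega=ns\,\Omega$ by (2.4). Hence

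$$\varphi_s(v^m)=\frac{f_m(ns)}{d_m}\,1. \tag{2.5}$$

Since $|f_m(0)|\le1$, Lemma 4 shows that $\pi_0$ is tempered.

For $\beta$, fix $i,j$ and put $\xi=L_iR_j\Omega$ and $y=u_{ij}-\delta_{ij}$. These vectors $\xi$ span $H_2$, and

$$\pi_s(u_{ij}-s\delta_{ij})\Omega=\sqrt{1-s^2}\,\gamma_2\,\xi .$$

Let $\psi$ be the derivative of $\varphi_s$ at $s=1$, as a functional on $\mathcal A$. Using $\varphi_1=\varepsilon$ and $\varepsilon(y)=0$, we get

$$\langle\xi,\beta(a)\xi\rangle=\lim_{s\to1}\frac{\varphi_s\big((u_{ij}-s\delta_{ij})\,a\,(u_{ij}-s\delta_{ij})\big)}{(1-s^2)\gamma_2^2}=-\frac{\psi(yay)}{2\gamma_2^2}. \tag{2.6}$$

Write $n=2\cosh\vartheta$, so that $d_m=\sinh((m+1)\vartheta)/\sinh\vartheta$. By (2.5), $\psi(v^m)$ is the scalar

$$\ell(m)=\frac{n\big((m+1)\coth((m+1)\vartheta)-\coth\vartheta\big)}{2\sinh\vartheta}=\alpha m+\alpha'+O(d_m^{-1}),$$

where $\alpha,\alpha'$ are constants.

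Let $m\ge2$. On $H_1\otimes H_m\otimes H_1$, let $S$ be the operator equal to $k$ on the isotypical component of $v^k$. Let $S'$ and $S''$ be the corresponding operators for the first two and the last two factors. The matrix $\psi(yv^my)$ is a matrix block of

$$\ell(S)-\ell(S')-\ell(S'')+\ell(m)=\alpha\,(S-S'-S''+m)+O(d_m^{-1}). \tag{2.7}$$

The operator $S-S'-S''+m$ vanishes on the components $v^{m\pm2}$. The component $v^m$ has multiplicity two. There the operator equals $2(p'+p''-1)$, where $p'$ and $p''$ project onto the copies of $H_m$ with $S'=m-1$ and $S''=m-1$, respectively. By (2.1), these copies are the ranges of the isometries

$$w'\zeta=\gamma_m\sum_{k,l}e_k\otimes L_kR_l^*\zeta\otimes e_l,\qquad w''\zeta=\gamma_m\sum_{k,l}e_k\otimes R_lL_k^*\zeta\otimes e_l .$$

By (2.3),

$$w'^*w''=\gamma_m^2\sum_{k,l}R_lL_k^*R_lL_k^*=(-1)^{m-1}d_m^{-1}.$$

Thus $\|p'+p''-1\|=d_m^{-1}$ on this component, and (2.7) has norm $O(d_m^{-1})$. By (2.6) and Lemma 4, each $\xi$ generates a tempered representation. Since $H_2$ is cyclic, $\beta$ is tempered. Q.E.D.

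## 3. The quantum groups $A_u(Q)$ and $B_u(Q)$ for arbitrary $Q$

**PROPOSITION 1.** *Each of (M) and (H) passes to finitely generated Hopf $*$-subalgebras and to free products.*

*Proof.* The Haar state and the reduced norm restrict to those of a Hopf $*$-subalgebra. So the first assertion follows by restricting representations.

Let $A=A_1*A_2$. Its Haar state is the free product of the two Haar states [W1]. For (M), take multiples of the given representations so that their sizes agree, and conjugate one of them by a Haar distributed unitary. Asymptotic freeness [V2] gives the conclusion.

For (H), we use Cuntz's rotation [Cu]. Write $L^2=\mathbb C\hat1\oplus\mathcal F_1\oplus\mathcal F_2$, where $\mathcal F_i$ is spanned by the reduced words ending in the $i$-th factor.

Given a representation $\kappa$ of $A_1$ on $K$, define $\operatorname{Ind}_1\kappa$ on $(\mathbb C\hat1\oplus\mathcal F_2)\otimes K$ as follows. The algebra $A_2$ acts by $\lambda\otimes1$. The algebra $A_1$ acts by $\kappa$ on $\hat1\otimes K$ and by $\lambda\otimes1$ on $\mathcal F_2\otimes K$. Define $\operatorname{Ind}_2$ symmetrically.

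The subspace $\hat1\otimes K$ is cyclic. The compression to it is $\kappa$ composed with the canonical expectation onto the first factor. This expectation is bounded for the reduced norms, so induction preserves temperedness.

Let $\pi^1_s$ and $\pi^2_s$ be paths as in (H) for the two factors. Then $\operatorname{Ind}_1\pi^1_s\oplus\operatorname{Ind}_2\pi^2_s$ is a continuous path with compact differences. It starts at a tempered representation. It ends at the sum of $\operatorname{Ind}_1\varepsilon\oplus\operatorname{Ind}_2\varepsilon$ and a tempered representation.

Now $\operatorname{Ind}_1\varepsilon\oplus\operatorname{Ind}_2\varepsilon$ acts on $\mathbb C^2\oplus\mathcal F_1\oplus\mathcal F_2$. Its restriction to each $A_i$ is $\varepsilon\oplus\lambda$, with the $i$-th basis vector of $\mathbb C^2$ carrying $\varepsilon$ and the other playing the role of $\hat1$. Keep the action of $A_1$ fixed, and conjugate that of $A_2$ by a path in $U(2)$ from the identity to the transposition. This changes the generators by operators of finite rank, and ends at the representation $\varepsilon\oplus\lambda$ of $A$. Concatenating the two paths proves (H). Q.E.D.

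**THEOREM 3.** *Let $Q\in GL(n,\mathbb C)$, and consider either $A_u(Q)$ or $B_u(Q)$. The following are equivalent:*

(i) *the Haar state is a trace;*

(ii) *the reduced norm has a strong matrix model;*

(iii) *the universal norm has a strong matrix model.*

*When these hold, every ideal norm has a strong matrix model. It can be obtained from any sequence as in (M) by perturbations of rank $o(N_k)$.*

*Proof.* A pointwise limit of traces is a trace, so each of (ii) and (iii) implies (i). Assume (i). By Theorem 1, it suffices to verify (M) and (H).

By Theorems 3 and 4 of [W2], our quantum group is a finite free product of quantum groups $A_u(P)$ with $P>0$ and $B_u(T)$ with $T\bar T$ scalar. Each factor has a tracial Haar state. The modular matrices of their fundamental representations are proportional to $P^t$ and $\bar TT^t$ (Sections 1 and 2 of [W2]). So $P$ is scalar and $T$ is a multiple of a unitary.

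After rescaling, $T$ is a symmetric or antisymmetric unitary. It is therefore unitarily congruent to $I_m$ or to

$$J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.$$

By Theorem 2 of [W2] and Proposition 1, we need only consider $B_u(I_m)$, $A_u(I_m)$ and $B_u(J)$.

The first is covered by Theorem 2. The quantum group $A_u(I_1)=C(\mathbb T)$ plainly satisfies both conditions. For $m\ge2$, Banica [B2] showed that $u\mapsto zu$ embeds the Hopf $*$-algebra of $A_u(I_m)$ into that of $C(\mathbb T)*B_u(I_m)$, where $z$ generates $C(\mathbb T)$. So Proposition 1 applies.

It remains to treat $B_u(J)$, with $J$ of size $m$. For $m=2$ this is $C(SU(2))$, for which both conditions are clear. Let $m\ge4$, and let $\mathcal A$ be the Hopf $*$-algebra of $B_u(I_m)$. The map $u\mapsto JuJ^{-1}$ is a Hopf automorphism of order two. Form the Hopf $*$-algebra $\mathcal A\rtimes\mathbb Z/2$, with group-like generator $g$. Its Haar state is $a+a'g\mapsto h(a)$.

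This crossed product satisfies (M), by inducing the representations $\rho_k$. It also satisfies (H). Indeed, by (2.4), each $\pi_s$ extends to it when $g$ acts on $V$ by $\bigoplus_{k\text{ even}}J^{\otimes k}$, which fixes $\Omega$. Since $\mathbb Z/2$ is finite, a representation of the crossed product is tempered whenever its restriction to $\mathcal A$ is.

Finally, $w=(u_{ij}g)$ is a unitary corepresentation with $\bar w=JwJ^{-1}$, and it satisfies the relations of $B_u(J)$. The tensor power $w^{\otimes k}$ is equivalent to $u^{\otimes k}g^k$. So its space of invariant vectors is zero for odd $k$, and has Catalan dimension for even $k$. By [B1], these are also the dimensions for $B_u(J)$.

Hence the induced Hopf map from $B_u(J)$ preserves the Haar state, and is therefore injective. Proposition 1 completes the proof. Q.E.D.

**COROLLARY 1.**

(1) *If the Haar state of $A_u(Q)$ or $B_u(Q)$ is a trace, then its universal and reduced $C^*$-algebras are MF, and hence stably finite.*

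(2) *For $A_u(I_n)$ with $n\ge2$, and for $B_u(I_n)$ and $B_u(J)$ of size $n\ge3$, the semigroup $\operatorname{Ext}(A_r)$ is not a group.*

*Proof.* (1) A strong matrix model embeds the algebra into $\prod_kM_{N_k}/\bigoplus_kM_{N_k}$.

(2) We follow the argument for free groups in [HT]. The embedding in (1) defines an extension of $A_r$ by the compact operators on $\bigoplus_k\mathbb C^{N_k}$. If it were invertible, it would have a completely positive contractive lift. Compressing to the blocks gives such maps $\Phi_k:A_r\to M_{N_k}$ with

$$\|\Phi_k(\lambda(u_{ij}))-U^{(k)}_{ij}\|\to0 .$$

Let $x=\sum_{i,j}\lambda(u_{ij})\otimes\overline{\lambda(u_{ij})}$. Apply $\Phi_k\otimes\overline{\Phi_k}$ to $x+x^*$ and evaluate at the maximally entangled vector. Since $\sum_{i,j}h(u_{ij}u_{ij}^*)=n$, we get $\|x+x^*\|\ge2n$.

Because $h$ is a trace, $\lambda'(u_{ji})=\overline{\lambda(u_{ij})}$ defines a representation, and $x=(\lambda\times\lambda')(\chi)$ with $\chi=\sum_iu_{ii}$. Thus $\|x+x^*\|\le\|\lambda(\chi+\chi^*)\|$. By [B1], [B2], this norm is $2\sqrt2$ for $A_u(I_n)$ and $4$ for the other two families. In each case it is less than $2n$, a contradiction. Q.E.D.

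*Concluding Remarks.*

(1) Theorem 1 applies to finitely generated discrete groups as well. Free groups satisfy (M) by residual finiteness and (H) by Proposition 1. So the MF property of $C_r^*(\mathbb F_n)$, first proved in [HT], is recovered without estimating norms of random matrices.

(2) Our matrices satisfy the defining relations asymptotically in operator norm. We do not prove that they can be chosen to satisfy them exactly. In particular, we do not decide whether the universal $C^*$-algebras $A_u(I_n)$ and $B_u(I_n)$ are residually finite dimensional for $n\ge3$.
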